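# A Sharp Boundary for Determining the Number of Factors and the Cointegration Rank in Large-Scale Time Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines when the number of dynamic factors in a $p$-dimensional time series can be learned from $T$ observations, where $p/T\to c\in(0,1)$ and the loadings and the noise covariance are unrestricted. The factor process splits into uncorrelated blocks. A block with autocorrelation matrices $R_h$ has strength $\kappa=\lambda_{\max}(\sum_{h\ne0}R_h\otimes R_h)$. For Gaussian data, no procedure can detect a block with $\kappa<c/(1-c)$ consistently and uniformly over the loadings. Conversely, a polynomial-time procedure that knows nothing about the dynamics finds all blocks with $\kappa>c/(1-c)$, also for non-Gaussian data. The same boundary decides whether an estimated index can have out-of-sample forecasting power. For unit-root series, a bounded cointegration rank in a VAR(1) model with stable roots of modulus at most $\phi$ can be estimated consistently if $c<(1-\phi)/(3+\phi)$, and cannot if the inequality is reversed.

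*Keywords:* Number of Factors, Cointegration Rank, Phase Transition, Contiguity, Large-scale Time Series

## 1 Introduction

A large panel of time series is often analyzed by assuming that a few linear combinations carry its serial dependence. The idea goes back to Box and Tiao (1977) and Tiao and Tsay (1989), and it underlies the factor models of Lam and Yao (2012) and Gao and Tsay (2019). Its counterpart for unit-root series is cointegration; see Johansen (1995) and Zhang, Robinson and Yao (2019). In both settings the analysis begins with a count, either of factors or of cointegrating relations.

Gao and Tsay (2021) extract factors group by group, count them at each level, extend the method to common trends, and use the factors for forecasting. Their guarantees, like those of Bai and Ng (2002), require pervasive loadings and a bounded noise covariance. In their example with 157 series and 479 observations, one standard rule selects 3 factors and another selects more than 50. This raises a basic question. When $p$ is comparable to $T$ and such assumptions are not granted, how many factors can the data reveal?

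Existing results in this regime concern particular statistics. Li, Wang and Yao (2017) find the phase transition of the lag-one sample autocovariance matrix under spherical noise. Onatski and Wang (2018) derive the limiting empirical distribution of Johansen's eigenvalues. Bykhovskaya and Gorin (2022) obtain the null distribution of a modified Johansen test, and leave the estimation of a finite cointegration rank for future work.

Limits that apply to whole classes of tests are known for independent observations (Onatski, Moreira and Hallin, 2013; Johnstone and Onatski, 2020). Closest in spirit to our results are the sharp spectral thresholds of Du, Hu and Lepsveridze (2026) and Yang, Sen and Lu (2026) for multi-view spiked models. These papers do not treat serial dependence hidden by an unknown linear transformation.

We give the exact answer for a fixed number of factors with general short-memory dynamics. For a single factor with autocorrelations $\rho_h$, the boundary is
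$$2\sum_{h\ge1}\rho_h^2=\frac{p}{T-p}.$$

The paper makes four contributions. First, we prove impossibility below the boundary for all procedures, with no restriction on computation or invariance. Second, we attain the boundary with one polynomial-time procedure, which adapts to the dynamics and to the number of factors. Third, we show that the boundary also governs forecasting. Finally, we obtain explicit limits for cointegration analysis. To our knowledge, these are the first sharp limits over all procedures for either counting problem.

Several tools are borrowed. The lower bound uses the conditioned second moment method, as in Perry, Wein, Bandeira and Moitra (2018). The estimator builds on the quasi-likelihood approach to source separation of Pham and Garat (1997). Its analysis uses a Fock space inequality in the manner of Lehner (1999), and theorems of Fan, Sun and Wang (2021) and Brailovskaya and van Handel (2024).

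Section 2 describes the model and the procedure, and Section 3 states the main theorems. Section 4 treats unit-root series and Section 5 concludes. The proofs are in the Appendix. We write $\|\cdot\|_2$ and $\|\cdot\|_F$ for the operator and Frobenius norms, $\langle A,B\rangle=\operatorname{tr}(A'B)$, and $\succeq$ for the positive semidefinite order. Matrices are vectorized by rows, and "w.p.a.1" means with probability approaching one. Throughout,
$$a=1-c,\qquad \gamma=c/(1-c).$$

## 2 Models and Methodology

### 2.1 Setting

We observe
$$y_t=L\begin{pmatrix}s_t\\ w_t\end{pmatrix},\qquad t=1,\dots,T,\tag{2.1}$$
where $L$ is an unknown nonsingular $p\times p$ matrix. The $k$-dimensional process $s_t$ is stationary, with mean zero, autocovariances $R_h=E s_{t+h}s_t'$ and $R_0=I_k$. The process $w_t$ is standardized white noise, independent of $s_t$. Neither $k$ nor the $R_h$ are known. With time in the rows, the model reads $Y=XL'$, where $X=[S,W]$.

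The number of factors is
$$r=\operatorname{rank}[R_1,R_2,\dots].$$
It is the smallest dimension of $f_t$ in a representation $y_t=Af_t+e_t$ with $e_t$ uncorrelated with the past of $y_t$.

Since $R_{-h}=R_h'$, a subspace that is invariant under all $R_h$ has an invariant orthogonal complement. After a rotation of $s_t$, we may therefore write $R_h=\operatorname{diag}(R_h^{(1)},R_h^{(2)},\dots)$, where no block has a nontrivial invariant subspace. Define
$$\kappa(R)=\lambda_{\max}\Big(\sum_{h\neq0}R_h\otimes R_h\Big).\tag{2.2}$$

Block $j$ has *strength* $\kappa_j=\kappa(R^{(j)})$ and contains $r_j=\operatorname{rank}[R_1^{(j)},R_2^{(j)},\dots]$ factors, so that $r=\sum_jr_j$. A block has zero strength exactly when it is white noise. Put
$$r^+=\sum_{j:\,\kappa_j>\gamma}r_j,$$
and let $R^+$ be the model obtained from $R$ by replacing each block with $\kappa_j<\gamma$ by white noise.

### 2.2 Estimation of the Number of Factors

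A *template* of size $q$ is a finitely supported sequence of rational $q\times q$ matrices $A_h$, $h\ne0$, such that $A_{-h}=A_h'$ and
$$H(\omega)=I_q+\sum_{h\ne0}A_he^{-ih\omega}$$
is positive definite for every $\omega$. Let $\mathbf H$ be the block Toeplitz matrix with $(t,u)$ block $A_{t-u}$, where $A_0=I_q$. Fix a list of all templates.

Put $m=\lfloor\log T\rfloor$, $T_2=\lfloor T/m\rfloor$ and $T_1=T-T_2$. The procedure has three steps.

1. For a $p\times q$ matrix $B$, let $z(B)$ stack $B'y_1,\dots,B'y_{T_1}$. For each of the first $m$ templates whose size is at most $m$, consider the Rayleigh quotient
$$z(B)'\mathbf H^{-1}z(B)\big/z(B)'z(B).$$
Keep the $m$ generalized eigenvectors with the smallest eigenvalues, using a uniformly random orthonormal basis within any multiple eigenspace.

2. Let $\widehat B$ be a basis for the span of the columns of all retained matrices. Normalize it by $\widehat B'\widehat\Sigma\widehat B=I$, where $\widehat\Sigma=T_1^{-1}\sum_{t\le T_1}y_ty_t'$. It has at most $m^3$ columns.

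3. On the remaining observations compute
$$\widehat\Gamma_h=T_2^{-1}\sum_{t=T_1+1}^{T-h}\widehat B'y_{t+h}y_t'\widehat B .$$
Let $\widehat r$ be the number of singular values of $[\widehat\Gamma_1,\dots,\widehat\Gamma_m]$ that exceed $T^{-1/4}$.

Step 1 solves at most $m$ eigenproblems of order at most $pm$. The procedure is affine invariant, so the law of $\widehat r$ does not depend on $L$.

### 2.3 Prediction

An *index forecast* is a triple $(b_1,b_2,h)$, with nonzero $b_1,b_2\in\mathbb R^p$ and $1\le h\le m$, that predicts $b_1'y_{t+h}$ from $b_2'y_t$. Its out-of-sample accuracy is
$$\varrho=\operatorname{Corr}(b_1'y_{t+h},\,b_2'y_t),$$
computed under the true law with the triple held fixed. Our forecast uses the lag that maximizes $\|\widehat\Gamma_h\|_2$. It takes $b_i=\widehat Bu_i$, where $u_1,u_2$ are the leading left and right singular vectors of that matrix.

## 3 Theoretical Properties

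**Assumption 1.** $p/T\to c\in(0,1)$, the law of $s_t$ is fixed, and no $\kappa_j$ equals $\gamma$.

**Assumption 2.** $\sum_h\|R_h\|_2<\infty$, and the one-step linear prediction error of $s_t$ has a nonsingular covariance. The process $s_t$ is either Gaussian, or linear with absolutely summable coefficients and independent innovation entries with bounded fourth moments.

**Assumption 3.** The entries of $W$ are i.i.d. from a fixed sub-exponential law with mean zero and variance one.

Assumption 2 allows the spectral density to be singular at some frequencies, which is needed in Section 4. We write $P_{R,L}$ and $E_{R,L}$ for the Gaussian model (2.1).

**Theorem 1.** *Suppose Assumptions 1 and 2 hold and the data are Gaussian. For every sequence of tests $\mathcal T(Y)\in[0,1]$,*
$$\sup_LE_{R^+,L}\mathcal T\to0\quad\Longrightarrow\quad\inf_LE_{R,L}\mathcal T\to0 .$$
*In particular, suppose an estimator of the number of factors is consistent under $R^+$, uniformly in $L$. Then under $R$ it converges to $r^+$ along some sequence of matrices $L$.*

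**Theorem 2.** *Under Assumptions 1–3, $P(r^+\le\widehat r\le r)\to1$ uniformly in $L$. If the data are Gaussian, then $P(\widehat r=r^+)\to1$ uniformly in $L$.*

Thus $r^+$ is exactly the number of factors that Gaussian data can reveal. The true number $r$ can be recovered if and only if every block that is not white noise has strength above $\gamma$.

**Theorem 3.** *Suppose Assumptions 1–3 hold.*

*(i) If $\kappa(R)<\gamma$ and the data are Gaussian, every index forecast constructed from $Y$ satisfies $\inf_LE_{R,L}|\varrho|\to0$.*

*(ii) If $\kappa(R)>\gamma$, there is a $\delta>0$ such that the forecast of Section 2.3 has $\varrho\ge\delta$ w.p.a.1, uniformly in $L$.*

**Remark 1.** (i) The lower bounds are minimax over $L$. For affine invariant procedures they hold at every $L$. Restrictions such as pervasive loadings, sparsity or known groups can overcome them, so Theorem 1 identifies when some restriction is indispensable.

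(ii) Theorem 1 excludes consistent detection. It does not exclude power above the size at a fixed level.

(iii) The boundary is also the minimax boundary over the distributions allowed by Assumptions 2 and 3, since these include the Gaussian law.

## 4 Extension to Unit-Root Nonstationary Time Series

Consider the error-correction model
$$\Delta y_t=\alpha(\beta'y_{t-1}-\mu)+\varepsilon_t,\qquad\varepsilon_t\ \text{i.i.d. }N(0,\Sigma).\tag{4.1}$$
Here $\alpha$ and $\beta$ are $p\times r$ matrices of rank $r$, and $\Sigma$ is an unknown positive definite matrix. The equilibrium error $z_t=\beta'y_t-\mu$ is a stationary VAR(1) process with coefficient $\Phi=I_r+\beta'\alpha$. The level of the series is unknown, that is, an arbitrary constant vector may be added to all $y_t$. There are $p-r$ common trends.

A linear change of coordinates makes $\Sigma=I_p$ and confines $\alpha$ and $\beta$ to the first $k\le2r$ coordinates. We hold this $k$-dimensional system fixed as $p$ grows and leave the change of coordinates unrestricted. Then $\Delta y_t$ follows (2.1), and we compute $\widehat r$ from the differences.

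We call a model *undetectable* if every test whose size tends to zero uniformly over random walks has worst-case power tending to zero. The worst case is over changes of coordinates and levels.

**Theorem 4.** *Let $p/T\to c\in(0,1)$ in model (4.1).*

*(i) Let $r=1$ and $\Phi=\phi$, and let $\rho^2$ be the squared multiple correlation between $z_{t-1}$ and $\Delta y_t$. Then*
$$\kappa=\frac{\rho^4+(\rho^2+\phi-1)^2}{1-\phi^2}.$$
*If $\kappa>\gamma$, then $P(\widehat r=1)\to1$. If $\kappa<\gamma$, the model is undetectable.*

*(ii) Fix $\phi\in[0,1)$. If $c<(1-\phi)/(3+\phi)$, then $P(\widehat r=r)\to1$ for every fixed $r\geq 0$ and every model whose $\Phi$ has spectral radius at most $\phi$. If $c>(1-\phi)/(3+\phi)$, some model with $r=1$ and $\Phi=\phi$ is undetectable.*

**Remark 2.** Even a white-noise equilibrium error can be undetectable once $p$ exceeds $T/3$. In finite-sample notation the condition in (ii) is $\phi<(T-3p)/(T+p)$. At the dimensions of the panel in Gao and Tsay (2021), $p=157$ and $T=479$, the right side is about $0.013$. For a system the size of their 56 group factors it is about $0.58$.

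## 5 Concluding Remarks

One spectral quantity, compared with $p/(T-p)$, decides which dynamic factors can be counted, whether index forecasting is possible, and when cointegration can be detected. The results assume a fixed number of factors and serially independent remaining components. A growing number of factors and the critical case $\kappa_j=\gamma$ remain open. The list of templates is designed to attain the boundary adaptively, and we have not studied its finite-sample performance.

## Appendix: Proofs

The letters $C$ and $\delta$ denote positive constants that do not depend on $T$. Let $\mathbf C=\operatorname{Cov}(\operatorname{vec}S)$. Assumption 2 gives $\|\mathbf C\|_2\le C$, $\det\mathbf C\ge e^{-CT}$, and, for deterministic $\mathbf M$,
$$\operatorname{Var}\{\operatorname{vec}(S)'\mathbf M\operatorname{vec}(S)\}\le CT\|\mathbf M\|_2^2.\tag{A.1}$$

We write $\mu\lhd\nu$ if $\nu(\mathcal A_T)\to0$ implies $\mu(\mathcal A_T)\to0$. A bounded Kullback–Leibler divergence $\mathrm{KL}(\mu\|\nu)$ implies $\mu\lhd\nu$. The matrix in (2.2) represents the self-adjoint map $\Psi(Q)=\sum_{h\ne0}R_hQR_h'$.

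**Lemma 1.** *$\kappa(R)=\max_j\kappa_j$. If $\kappa_j>0$, there is a positive definite $Q_j$ with $\sum_{h\ne0}R_h^{(j)}Q_jR_h^{(j)\prime}=\kappa_jQ_j$.*

**Proof.** For a singular value decomposition $Q=UDV'$,
$$\langle Q,\Psi Q\rangle=\sum_{h\ne0}\langle D^{1/2}U'R_hUD^{1/2},\,D^{1/2}V'R_hVD^{1/2}\rangle .$$
This is at most the average of the values of the same form at $UDU'$ and $VDV'$. Hence $\Psi$ has a positive semidefinite leading eigenmatrix $Q$. One of its diagonal blocks is nonzero and is an eigenmatrix for that block, which proves the first claim.

For a single block and $x\in\ker Q$, we have $\sum_hx'R_hQR_h'x=0$. So $\ker Q$ is invariant under all $R_h$, and is therefore trivial. $\square$

For Gaussian $S$, let $\pi$ be the density of $\operatorname{span}(S)$ with respect to the uniform law on $k$-dimensional subspaces of $\mathbb R^T$. For a $p$-dimensional subspace $V$, let $\Lambda(V)$ be the average of $\pi(\sigma)$ over uniform $\sigma\subset V$.

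**Lemma 2.** *If $\kappa(R)<\gamma$, the law with density $\Lambda$ is contiguous to the uniform law of $V$.*

**Proof.** Let $\mathcal G$ be the event that $\|S'S/T-I\|_2\le T^{-1/4}$ and that finitely many further conditions, given in Step 3, hold. Put $\pi_{\mathcal G}(\sigma)=\pi(\sigma)P(\mathcal G\mid\operatorname{span}S=\sigma)$, and let $\Lambda_{\mathcal G}$ be its average over $\sigma\subset V$. Since $E(\Lambda-\Lambda_{\mathcal G})=P(\mathcal G^c)$, it suffices to show that $P(\mathcal G)\to1$ and $E\Lambda_{\mathcal G}^2=O(1)$.

Define
$$\psi(Q)=-\tfrac12\log\det(I-Q'Q)=\sum_{j\ge1}\frac{\operatorname{tr}(Q'Q)^j}{2j},$$
which is convex on $\|Q\|_2<1$. For independent uniform $k$-frames $U,\widetilde U$ in $\mathbb R^n$, the overlap $Q=U'\widetilde U$ has density $\omega_ne^{-(n-2k-1)\psi(Q)}$ (Eaton, 1989, Chapter 7). The constant $\omega_n$ increases with $n$ and is $O(n^{k^2/2})$.

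Let $\sigma,\widetilde\sigma$ be independent uniform subspaces of a common uniform $V$. Their joint law is rotation invariant, so it is determined by the overlap. Its density relative to two independent uniform subspaces of $\mathbb R^T$ is $(\omega_p/\omega_T)e^{(T-p)\psi(Q)}$. Therefore
$$E\Lambda_{\mathcal G}^2=E\,\pi_{\mathcal G}(\sigma)\pi_{\mathcal G}(\widetilde\sigma)\le E\big[e^{(T-p)\psi(Q)};\,\mathcal G\cap\widetilde{\mathcal G}\big].\tag{A.2}$$
On the right, $\widetilde S$ is an independent copy of $S$ and $Q=(S'S)^{-1/2}S'\widetilde S(\widetilde S'\widetilde S)^{-1/2}$. The inequality also holds with both expectations restricted to a set of singular values of $Q$. With $D=S'\widetilde S/T$, we have $\|Q-D\|_F\le CT^{-1/4}\|D\|_F$ on $\mathcal G\cap\widetilde{\mathcal G}$.

Since $1+\gamma=1/a$, we can fix $\lambda$ with $1+\kappa(R)<\lambda<1/a$. Write $\operatorname{vec}S=\mathbf C^{1/2}g$ and $\operatorname{vec}\widetilde S=\mathbf C^{1/2}\widetilde g$ with standard normal $g,\widetilde g$. For a $k\times k$ matrix $\Theta$, put $J_\Theta=\mathbf C^{1/2}(I_T\otimes\Theta)\mathbf C^{1/2}$. Then $T\langle\Theta,D\rangle=g'J_\Theta\widetilde g$ and $\|J_\Theta\|_2\le C\|\Theta\|_F$. For large $T$,
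$$\|J_\Theta\|_F^2=T\sum_{|h|<T}\Big(1-\frac{|h|}T\Big)\langle\Theta,R_h\Theta R_h'\rangle\le T\lambda\|\Theta\|_F^2.\tag{A.3}$$

*Step 1: large overlaps.* On $\mathcal G$, the density of $S$ relative to an i.i.d. normal matrix is at most $(\det\mathbf C)^{-1/2}e^{kT}$. Thus $\pi_{\mathcal G}\le e^{CT}$. The region $\psi(Q)>\psi_0$ contributes at most $Ce^{2CT}\omega_pe^{-(p-2k-1)\psi_0}$ to the middle term of (A.2). This tends to zero for a large fixed $\psi_0$.

*Step 2: small overlaps.* For $\|\Theta\|_F=1$ and $0\le u\le2\delta$, apply Chernoff's bound with $x=u/\lambda$. Using $Ee^{xg'J_\Theta\widetilde g}=\det(I-x^2J_\Theta'J_\Theta)^{-1/2}$ and (A.3), we get
$$P(\langle\Theta,D\rangle\ge u)\le\exp\{-(1-C\delta^2)Tu^2/(2\lambda)\}.$$
A finite $\delta$-net of matrices $\Theta$ then gives
$$P(\|D\|_F\ge u)\le C_\delta\exp\{-(1-C\delta)Tu^2/(2\lambda)\}.$$
On $\{\|Q\|_F\le\delta\}\cap\mathcal G\cap\widetilde{\mathcal G}$, we have $\|D\|_F\le2\delta$ and $(T-p)\psi(Q)\le(a+C\delta)T\|D\|_F^2/2$. Since $a<1/\lambda$, integrating the tail shows that this region contributes $O(1)$ for a small fixed $\delta$.

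*Step 3: intermediate overlaps.* For a $Tk\times Tk$ matrix $K$, let $\mathcal E(K)$ be the average of the $T$ diagonal blocks of $\mathbf C^{1/2}K\mathbf C^{1/2}$. Then $\langle J_\Theta,K\rangle=T\langle\Theta,\mathcal E(K)\rangle$, so (A.3) gives $\|\mathcal E(K)\|_F^2\le(\lambda/T)\|K\|_F^2$. Since $R_0=I$, we also have $\|\mathcal E(K)\|_2\le\|K\|_2$.

Both bounds hold for complex $K$. The Riesz–Thorin theorem for Schatten classes therefore yields
$$\operatorname{tr}\{\mathcal E(K)'\mathcal E(K)\}^j\le(\lambda/T)\operatorname{tr}(K'K)^j,\qquad j\ge1.$$
Summing over $j$, for $\|K\|_2<1$,
$$\psi(K)\ge(T/\lambda)\,\psi(\mathcal E(K)).\tag{A.4}$$

Cover the compact set $\{\|Q\|_F\ge\delta,\ \psi(Q)\le\psi_0\}$ by finitely many $\epsilon$-balls with centers in the set. For a center $Q_0$, take $\Theta=\nabla\psi(Q_0)/\lambda$, with singular value decomposition $J_\Theta=\sum_id_ie_i\widetilde e_i'$. Define $\rho_i\in[0,1)$ by $\rho_i/(1-\rho_i^2)=d_i$, and put $K=\sum_i\rho_ie_i\widetilde e_i'$.

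For every center, include in $\mathcal G$ the condition
$$\sum_i\rho_id_i\{(e_i'g)^2-1\}\le T^{3/4},$$
and the same condition with $\widetilde e_i$ in place of $e_i$. Chebyshev's inequality gives $P(\mathcal G)\to1$. The choices of $\psi_0$ and $\delta$ did not depend on these conditions.

With $\xi_i=e_i'g$ and $\widetilde\xi_i=\widetilde e_i'\widetilde g$, the product
$$\prod_i(1-\rho_i^2)^{-1/2}\exp\{d_i\xi_i\widetilde\xi_i-\rho_id_i(\xi_i^2+\widetilde\xi_i^2)/2\}$$
is the likelihood ratio of normal pairs with correlations $\rho_i$. It has mean one. Hence, by (A.4) and the convexity of $\psi$,
$$\begin{aligned}\log E[e^{T\langle\Theta,D\rangle};\mathcal G\cap\widetilde{\mathcal G}]&\le\langle J_\Theta,K\rangle-\psi(K)+T^{3/4}\\&\le T\{\langle\Theta,\mathcal E(K)\rangle-\psi(\mathcal E(K))/\lambda\}+T^{3/4}\\&\le T\{\langle\Theta,Q_0\rangle-\psi(Q_0)/\lambda\}+T^{3/4}.\end{aligned}$$
By Markov's inequality, the ball around $Q_0$ contributes at most
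$$\exp[-T\{(1/\lambda-a)\psi(Q_0)-C\epsilon-o(1)\}]$$
to (A.2). Since $\psi(Q_0)\ge\delta^2/2$, this tends to zero for small $\epsilon$. $\square$

**Proof of Theorem 1.** Suppose we are given data of smaller dimension that contain either only the blocks with $\kappa_j<\gamma$, or only white noise. Appending an independent simulated copy of the other blocks produces data from $R$ or $R^+$, respectively. By Lemma 1 we may therefore assume that $\kappa(R)<\gamma$ and that $R^+$ is white noise.

The upper triangular matrices with positive diagonal act on the model by $Y\mapsto Y\Delta$. This group is solvable, so the Hunt–Stein theorem applies (Lehmann and Romano, 2005, Theorem 8.5.1). It gives an invariant test $\overline{\mathcal T}$ whose expectation, in each of the two models, lies between the infimum and the supremum over $L$ of that of $\mathcal T$.

The test $\overline{\mathcal T}$ is a function of the frame $U$ in the Gram–Schmidt factorization $Y=U\Delta$. Under white noise $U$ has the uniform law $\mu_0$, and $E_{\mu_0}\overline{\mathcal T}\to0$. We construct laws $\mu_3\lhd\mu_2\lhd\mu_1\lhd\mu_0$ such that $\mu_3$ is the law of $U$ under $P_{R,L}$ for a random $L$. Then
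$$\inf_LE_{R,L}\mathcal T\le E_{\mu_3}\overline{\mathcal T}\to0,$$
as required.

*The law $\mu_1$.* Given a $p\times k$ matrix $x$ of rank $k$, draw $U$ with density $\pi(\operatorname{span}Ux)$ relative to $\mu_0$. Let $\mu_1$ be the resulting law when $x$ has i.i.d. standard normal entries. Its density is $\Lambda(\operatorname{span}U)$, so $\mu_1\lhd\mu_0$ by Lemma 2.

*The law $\mu_2$.* Use the same construction with $x=\Delta O$. Here $\Delta$ is the triangular factor of an i.i.d. normal $T\times p$ matrix. Its entries are independent, with $\Delta_{ii}^2\sim\chi^2_{T-i+1}$ and $\Delta_{ij}\sim N(0,1)$ for $j>i$. The independent $p\times k$ matrix $O$ has independent rows $o_i\sim N(0,v_iI_k)$, where
$$v_i=\frac{T-p}{(T-i)(T-i+1)},\qquad\text{so that}\qquad(T-i+1)v_i+\sum_{j>i}v_j=1 .$$

Condition on $\Delta_{ii}$ and on the rows of $O$ and $\Delta$ below row $i$. These determine the later rows of $x$, and row $i$ of $x$ is $N(0,\Omega_i)$ with
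$$\Omega_i=\Delta_{ii}^2v_iI_k+\sum_{j>i}o_jo_j'.$$
Uniformly in $i$, we have $E\Omega_i=I_k$, $E\|\Omega_i-I\|_F^4=O(T^{-2})$ and $E(\Delta_{ii}^2v_i)^{-2}=O(1)$. Also,
$$\mathrm{KL}(N(0,\Omega)\|N(0,I))\le\|\Omega-I\|_F^2/\{2\lambda_{\min}(\Omega)\}.$$
By the chain rule and convexity, the divergence of $x$ from an i.i.d. normal matrix is $O(p/T)$. Data processing gives $\mathrm{KL}(\mu_2\|\mu_1)=O(1)$.

*The law $\mu_3$.* For an i.i.d. normal matrix, $U$ and $\Delta$ are independent. Hence $\mu_2$ is the law of the frame of a matrix $Y$ that, given $O$, has density $\pi(\operatorname{span}YO)$ relative to the i.i.d. normal law. Such a matrix is
$$Y=[\,S(S'S)^{-1/2}\Xi,\ W\,]\,\overline O'.$$
Here $\overline O$ is an orthogonal matrix whose first $k$ columns span the columns of $O$. The independent $k\times k$ matrix $\Xi$ has density proportional to $|\det\Xi|^{T-k}e^{-\|\Xi\|_F^2/2}$.

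Let $\mu_3$ be the law of the frame of $[S\Xi/\sqrt T,\,W]\overline O'$. This matrix follows (2.1) with a random $L$ that is independent of $(S,W)$. It is obtained by replacing $\Xi$ with $F\Xi$, where $F=(S'S/T)^{1/2}=I+O_p(T^{-1/2})$. Given $S$, the divergence of the law of $F\Xi$ from that of $\Xi$ is
$$\tfrac T2\{\operatorname{tr}F^2-k-\log\det F^2\}=O_p(1).$$
Thus $\mu_3\lhd\mu_2$. The assertion about estimators follows by taking $\mathcal T$ to be the indicator that the estimate differs from $r^+$. $\square$

For a $Tq\times Tq$ matrix $\mathbf H$, let $\tau(\mathbf H)$ be the average of its $T$ diagonal blocks.

**Lemma 3.** *Let $\mathbf H$ be deterministic and symmetric, with eigenvalues in $[1/C,C]$. Let $V_0\subset\mathbb R^T$ be a uniform random subspace with $\dim V_0/T\to c$. For each $\epsilon>0$, w.p.a.1,*
$$\mathbf H^{-1}\succeq I_T\otimes\{a\,\tau(\mathbf H)^{-1}-\epsilon I_q\}\quad\text{as quadratic forms on }V_0\otimes\mathbb R^q .$$

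**Proof.** By a congruence we may assume $\tau(\mathbf H)=I_q$.

We use the following theorem of Fan, Sun and Wang (2021, Section 4). Let $Z_T$ be a GOE matrix with limiting spectrum $[-2,2]$, and let $\mathbf D_T$ be a finite family of deterministic matrices with bounded norms. Let $x$ be a semicircular element free from the algebra of $T\times T$ matrices. For each self-adjoint polynomial $f$ and each $\epsilon>0$, almost surely for large $T$, the spectrum of $f(Z_T,\mathbf D_T)$ lies within $\epsilon$ of that of $f(x,\mathbf D_T)$.

Consequently, almost surely, $\limsup\|f(Z_T,\mathbf D_T)\|\le\limsup\|f(x,\mathbf D_T)\|$ for all polynomials $f$. Sending $x$ to $Z_T$ thus defines a $*$-homomorphism between the $C^*$-algebras generated by these sequences modulo null sequences. It preserves continuous functional calculus and the positivity of $q\times q$ matrices. Matrix inequalities in the free model therefore pass to the GOE model with an error $o(1)$.

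The free product of the two algebras acts on the Fock space spanned by the vacuum and the alternating words. Write $\tau$ also for its trace, applied entrywise. For $i=1,2$, let $E_i$ project onto the vacuum and the words that do not begin with a letter from algebra $i$. Then $E_1+E_2\succeq I$, and $E_iyE_i=\tau(y)E_i$ for $y$ in algebra $i$.

Suppose $y_i$ is a positive invertible $q\times q$ matrix over algebra $i$ with $\tau(y_i^{-1})=I_q$. Then $y_i^{-1/2}E_i$ is a contraction, so $E_i\preceq y_i$. It follows that $y_1+y_2\succeq I$.

Choose a continuous function $f\ge c$ that equals $c$ up to a point slightly beyond the $c$-quantile of the semicircle law, and then rises steeply to a large value. We can arrange that $\nu=\tau(f(x)^{-1})\le1+\epsilon/2$. Taking $y_1=\mathbf H^{-1}$ and $y_2=\nu f(x)\otimes I_q$ gives, w.p.a.1,
$$\mathbf H^{-1}+\nu f(Z_T)\otimes I_q\succeq(1-\epsilon/2)I.$$
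Realize $V_0$ as the span of the eigenvectors of $Z_T$ with the $\dim V_0$ smallest eigenvalues. Then $f(Z_T)=c$ on $V_0$ w.p.a.1, and the lemma follows. $\square$

**Lemma 4.** *Suppose Assumptions 1–3 hold. Let $A_h$, $h\neq 0$, be absolutely summable $q\times q$ matrices with $A_{-h}=A_h'$, with $H(\omega)$ positive definite for all $\omega$, and with $\kappa(A)<\gamma$. Partition*
$$\mathbf G=T^{-1}(X\otimes I_q)'(\mathbf H^{-1}-aI)(X\otimes I_q)$$
*according to $X=[S,W]$. Then $\mathbf G_{22}\succeq\delta I$ w.p.a.1, and in probability*
$$\mathbf G_{11}-\mathbf G_{12}\mathbf G_{22}^{-1}\mathbf G_{21}\to a^2\Big(\gamma I-\sum_{h\ne0}R_h\otimes A_h\Big).$$

**Proof.** Write $\mathbf H=I+\mathbf A$ and $\mathbf H_\theta=I+\theta\mathbf A$ for $\theta\in[0,1]$, and define $\mathbf G_{22}(\theta)$ accordingly. Let $V_0=\operatorname{span}W$ and $\mathbf W=T^{-1/2}W\otimes I_q$. By Bai and Yin (1993), the singular values of $\mathbf W$ lie in $[\delta,C]$ w.p.a.1.

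*Step 1: Gaussian noise.* Since $\theta^2\kappa(A)<\gamma$, the equation
$$a\Big(\gamma N-\theta^2\sum_{h\ne0}A_hNA_h'\Big)=I_q$$
has a symmetric solution $N$, bounded uniformly in $\theta$. For small $\eta>0$, apply Lemma 3 to $\widetilde{\mathbf H}=(\mathbf H_\theta^{-1}-\eta I_T\otimes N)^{-1}$. We have
$$\tau(\widetilde{\mathbf H})=I+\eta\Big(N+\theta^2\sum_{h\ne0}A_hNA_h'\Big)+O(\eta^2)+o(1).$$
Using $c=a\gamma$, we obtain $\mathbf H_\theta^{-1}\succeq(a+\eta-C\eta^2)I$ on $V_0\otimes\mathbb R^q$ w.p.a.1. Hence $\mathbf G_{22}(\theta)\succeq\delta I$ w.p.a.1, with $\delta$ independent of $\theta$.

*Step 2: general noise.* Consider
$$\mathbf L_\theta=\begin{pmatrix}0&\mathbf W'&\mathbf W'\\ \mathbf W&-\mathbf H_\theta&0\\ \mathbf W&0&a^{-1}I\end{pmatrix}.$$
The Schur complement of its last two diagonal blocks is $\mathbf G_{22}(\theta)$. So $\mathbf L_\theta$ has a bounded inverse if and only if $\mathbf G_{22}(\theta)$ does.

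We use Brailovskaya and van Handel (2024, Theorem 2.6). Suppose a symmetric matrix of order $d$ is a deterministic matrix plus independent centered terms of norm at most $b$. With probability at least $1-de^{-u}$, its spectrum is within Hausdorff distance
$$C(\sigma_*u^{1/2}+b^{1/3}\sigma^{2/3}u^{2/3}+bu)$$
of that of the Gaussian matrix with the same mean and covariance. Here $\sigma^2$ is the norm of the expected square of the random part, and $\sigma_*^2$ is the largest variance of a bilinear form in unit vectors.

Truncating the entries of $W$ at $\log^2T$ and restandardizing changes $\mathbf W$ by $o_p(1)$ in norm. We then have $b=O(T^{-1/2}\log^2T)$, $\sigma=O(1)$ and $\sigma_*=O(T^{-1/2})$. Take $u=2\log T$. By Step 1, for each $\theta$, w.p.a.1 the matrix $\mathbf G_{22}(\theta)$ has no eigenvalue in $(-\delta,\delta)$.

Lipschitz continuity and a finite grid make this simultaneous in $\theta\in[0,1]$, with a smaller $\delta$. Since $\mathbf G_{22}(0)=c\mathbf W'\mathbf W$ is positive definite, $\mathbf G_{22}(\theta)\succeq\delta I$ on the whole interval.

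*Step 3: the Schur complement.* Define the symmetric matrix $\mathbf F_\theta$ by
$$y'\mathbf F_\theta y=\min_{v\in V_0\otimes\mathbb R^q}(y+v)'(\mathbf H_\theta^{-1}-aI)(y+v).$$
By Step 2, w.p.a.1 it extends to a uniformly bounded analytic function of $\theta$ on a fixed complex neighborhood of $[0,1]$.

Let $\mathbf P$ project onto $V_0\otimes\mathbb R^q$, and put $\mathbf P^\perp=I-\mathbf P$. For $y$ orthogonal to this space and the minimizing $v$, the vector $\zeta=\mathbf H_\theta^{-1}(y+v)$ satisfies $\mathbf P\zeta=av$. Thus $(\mathbf H_\theta-\mathbf P/a)\zeta=y$, and the minimum equals $y'\zeta-ay'y$. For small $\theta$ this gives
$$\mathbf F_\theta=\mathbf P^\perp\{(\mathbf H_\theta-\mathbf P/a)^{-1}-aI\}\mathbf P^\perp .$$

Put $\mathbf P_0=\mathbf P/c-I$. Then $\mathbf H_\theta-\mathbf P/a=\theta\mathbf A-\mathbf P_0^{-1}$ and $\mathbf P^\perp\mathbf P_0=-\mathbf P^\perp$, so
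$$\mathbf F_\theta=c\mathbf P^\perp-\sum_{j\ge1}\theta^j\,\mathbf P^\perp\mathbf A(\mathbf P_0\mathbf A)^{j-1}\mathbf P^\perp,\qquad\mathbf P^\perp=aI-c\mathbf P_0.\tag{A.5}$$

The projection onto $V_0$ is asymptotically free from Toeplitz matrices with summable coefficients. To see this, embed $W$ as a corner of a Wigner matrix. Wigner matrices with finite moments are asymptotically free from bounded deterministic matrices (Anderson, Guionnet and Zeitouni, 2010, Theorem 5.4.5). So the mixed moments have the same limits as for Gaussian $W$, where $WW'$ is orthogonally invariant. Finally, the projection is a continuous function of $WW'/T$, by the bounds on the singular values.

Fix a $k\times q$ matrix $M$. Let $y=\operatorname{vec}(SM)$, whose covariance $\mathbf C_M$ has blocks $M'R_{t-u}M$. Each of the $q^2$ scalar Toeplitz components of $\mathbf A$ has trace zero, and $T^{-1}\operatorname{tr}\mathbf P_0\to0$.

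Consider an alternating word in $\mathbf A$ and $\mathbf P_0$ that contains $\mathbf P_0$. Its normalized trace against $\mathbf C_M$ tends to zero. Indeed, absorb any initial or final $\mathbf A$ into $\mathbf C_M$, and split each component of the result into a scalar and a centered part. Every resulting term is an alternating product of centered factors.

Only the terms $caI-\theta a^2\mathbf A$ in (A.5) survive. The Taylor coefficients of $T^{-1}\operatorname{tr}(\mathbf F_\theta\mathbf C_M)$ therefore converge in probability to those of
$$a^2\Big\{\gamma\|M\|_F^2-\theta\sum_{h\ne0}\langle M,R_hMA_h'\rangle\Big\}.$$
Vitali's theorem, applied along almost surely convergent subsequences, gives convergence at $\theta=1$.

The Schur complement evaluated at $M$ is $T^{-1}y'\mathbf F_1y$. Since $S$ is independent of $W$, (A.1) shows that it differs from $T^{-1}\operatorname{tr}(\mathbf F_1\mathbf C_M)$ by $o_p(1)$. Polarization completes the proof. $\square$

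**Proof of Theorem 2.** By invariance take $L=I$. We apply Lemma 4 to the first $T_1$ observations. The case $A=0$ shows that the eigenvalues of $\widehat\Sigma$ lie in $[\delta,C]$ w.p.a.1. In particular $\|\widehat B\|_2\le C$. Let $\widehat M$ consist of the first $k$ rows of $\widehat B$.

*Upper bound.* The last $T_2$ noise vectors are independent of $(\widehat B,S)$. Given $(\widehat B,S)$, each entry of a term of $\widehat\Gamma_h$ that involves the noise is an average of uncorrelated centered variables. Its conditional variance is $O_p(1/T_2)$, uniformly over entries and lags. The sample autocovariances of $s_t$ are controlled by (A.1). There are at most $m^7$ entries, so
$$\sum_{h\le m}\|\widehat\Gamma_h-\widehat M'R_h\widehat M\|_F^2=O_p(m^7/T_2)=o_p(T^{-1/2}).\tag{A.6}$$
The matrix $\mathcal R=[\widehat M'R_1\widehat M,\dots,\widehat M'R_m\widehat M]$ has rank at most $r$. Hence $\widehat r\le r$ w.p.a.1.

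*Lower bound.* Assume $r^+\ge1$. List the blocks with $\kappa_j>\gamma$ first, and let $q$ be their total dimension. With $j$ ranging over these blocks and $Q_j$ from Lemma 1, set
$$A_h=\operatorname{diag}\big\{(\gamma/\kappa_j)R_h^{(j)}\big\},\qquad M_0=\begin{pmatrix}\operatorname{diag}(Q_j)\\0\end{pmatrix}.$$
The function $H(\omega)$ is positive definite because $\gamma/\kappa_j<1$. By Lemma 1,
$$\kappa(A)=\max_j\gamma^2/\kappa_j<\gamma,\qquad\sum_{h\ne0}R_hM_0A_h'=\gamma M_0 .$$

Let $B_0$ be the $p\times q$ matrix whose first $k$ rows are $M_0$ and whose remaining rows have vectorization $-\mathbf G_{22}^{-1}\mathbf G_{21}\operatorname{vec}M_0$. Lemma 4 gives $\|B_0\|_F\le C$ w.p.a.1 and $\mathbf G\operatorname{vec}B_0\to0$.

For a small fixed $\eta$, choose a template $\widetilde A$ with $\sum_h\|\widetilde A_h-A_h\|_2\le\eta$. It is used in Step 1 of the procedure for all large $T$. Its matrix $\widetilde{\mathbf G}$ satisfies $\|\widetilde{\mathbf G}-\mathbf G\|_2\le C\eta$ w.p.a.1, where the constants here and below do not depend on $\eta$. Thus $\widetilde{\mathbf G}_{22}\succeq(\delta/2)I$ and $\|\widetilde{\mathbf G}\operatorname{vec}B_0\|_2\le C\eta$.

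The retained matrices are the eigenvectors of the pencil $(\widetilde{\mathbf G},\widehat\Sigma\otimes I_q)$ with the $m$ smallest eigenvalues. By the Courant–Fischer theorem, all eigenvalues but the $kq$ smallest are at least $\delta/C$. Expanding $B_0$ in the eigenbasis shows that it is within $C\eta$ of the span of the retained matrices.

There is therefore a matrix $\Omega$ with $\|\widehat B\Omega-B_0\|_F\le C\eta$, and $\|\Omega\|_2\le C$ by the normalization of $\widehat B$. In particular, $\widehat M\Omega=M_0+O(\eta)$.

For a large fixed $h_0$, the matrix $[M_0'R_1M_0,\dots,M_0'R_{h_0}M_0]$ has rank $r^+$. It is within $C\eta$ of
$$\Omega'[\widehat M'R_1\widehat M,\dots,\widehat M'R_{h_0}\widehat M](I_{h_0}\otimes\Omega).$$
For small $\eta$ it follows that, w.p.a.1,
$$\text{the }r^+\text{-th singular value of the first }h_0\text{ blocks of }\mathcal R\text{ is at least }\delta.\tag{A.7}$$
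Together with (A.6), this gives $\widehat r\ge r^+$ w.p.a.1.

*Gaussian data.* Under $R^+$ the two bounds coincide, so $P(\widehat r\ne r^+)\to0$. Apply Theorem 1 to $\mathcal T=P(\widehat r\ne r^+\mid Y)$. Its expectation under $R$ does not depend on $L$, so it tends to zero for every $L$. $\square$

**Proof of Theorem 3.** (i) Choose $\epsilon>0$ such that $\kappa(R)<c'/(1-c')$, where $c'=c/(1+\epsilon)$. In a sample of length $\lceil(1+\epsilon)T\rceil$, construct the forecast from the first $T$ observations. Compute its sample correlation $\widehat\varrho$ on the others.

After normalizing $L'b_1$ and $L'b_2$ to unit length, the argument for (A.6) gives $\widehat\varrho-\varrho=o_p(1)$ uniformly in $L$. The sample variances are handled in the same way, using Gaussian fourth moments. Under white noise $\varrho=0$, so the test $1\{|\widehat\varrho|>\delta\}$ has size tending to zero. Theorem 1 gives $\inf_LP_{R,L}(|\varrho|>2\delta)\to0$. Since $\delta$ is arbitrary and $|\varrho|\le1$, the claim follows.

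(ii) Take $L=I$. Lemma 1 gives $r^+\ge1$. By (A.6) and (A.7), the selected lag and singular vectors satisfy $u_1'\widehat M'R_h\widehat Mu_2\ge\delta$ w.p.a.1. This is the covariance of the two indices. Their variances are $\|\widehat Bu_i\|_2^2\le C$, which proves the claim. $\square$

**Proof of Theorem 4.** Choose coordinates in the $k$-dimensional system such that its differences $s_t$ and the equilibrium error $z_t$ have identity covariances. Keep the notation $\alpha,\beta,\Phi$ in these coordinates. Then
$$s_t=\alpha z_{t-1}+\varepsilon_t,\qquad z_t=z_{t-1}+\beta's_t .$$
It follows that $Es_tz_t'=\alpha+\beta$ and $R_h=\alpha\Phi^{h-1}(\alpha+\beta)'$ for $h\ge1$.

The identity $\operatorname{Cov}(z_t)=I$ gives $(\alpha+\beta)'(\alpha+\beta)=\alpha'\alpha$. Hence the number of factors of $\Delta y_t$ equals the cointegration rank. For the negative statements, the Hunt–Stein theorem for translations first reduces any test to a function of the differences, to which Theorem 1 applies.

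(i) Here $\|\alpha\|_2^2=\|\alpha+\beta\|_2^2=\rho^2$ and $\alpha'(\alpha+\beta)=\rho^2+\phi-1$. The matrix in (2.2) equals $(uv'+vu')/(1-\phi^2)$, with $u=\alpha\otimes\alpha$ and $v=(\alpha+\beta)\otimes(\alpha+\beta)$. Its largest eigenvalue is $(\|u\|_2\|v\|_2+u'v)/(1-\phi^2)$, which is the stated formula. Exactly one block is not white noise, so Theorems 1 and 2 give the result.

(ii) The inequality $c<(1-\phi)/(3+\phi)$ is equivalent to $\gamma<(1-\phi)/\{2(1+\phi)\}$. A single AR(1) series together with $p-1$ independent random walks has $\rho^2=(1-\phi)/2$, and hence $\kappa=(1-\phi)/\{2(1+\phi)\}$. This proves the negative statement.

For the positive statement, we show that every block that is not white noise has at least this strength. Let $\Pi$ be the orthogonal projection onto such a block. It commutes with $\sum_hR_h$, whose kernel is $\operatorname{span}\beta$ by Granger's representation theorem (Johansen, 1995, Theorem 4.2). Thus $\Pi\beta=\beta\Pi_0$ for an idempotent $r\times r$ matrix $\Pi_0$.

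The processes $\Pi_0'\Delta z_t$ and $(I-\Pi_0')\Delta z_t$ are uncorrelated at all lags. The same holds for the levels, because $z_t$ is the mean-square limit of $n^{-1}\sum_{j\le n}(z_t-z_{t-j})$. Lags zero and one show that $\Pi_0$ is an orthogonal projection commuting with $\Phi$. Moreover $\Pi_0\ne0$. Otherwise $\Pi s_t$ would be uncorrelated with the process $z_t$, so that $\Pi\alpha=0$ and the block would be white noise.

Take a complex vector $v$ in the range of $\Pi_0$ with $v^*\Phi=\vartheta v^*$, where $|\vartheta|\le\phi$. The unit vector $x=\beta v/\|\beta v\|_2$ lies in the complexified block, and $x^*s_t$ is the standardized difference of an AR(1) process with coefficient $\vartheta$. For $h\ge1$,
$$x^*R_hx=-\frac{(1-\vartheta)^2\vartheta^{h-1}}{2(1-\operatorname{Re}\vartheta)}.$$
Evaluating the Hermitian form of $\Psi$ at $xx^*$ gives
$$\kappa_j\ge\sum_{h\ne0}|x^*R_hx|^2=\frac{|1-\vartheta|^4}{2(1-\operatorname{Re}\vartheta)^2(1-|\vartheta|^2)}\ge\frac{1-|\vartheta|}{2(1+|\vartheta|)}\ge\frac{1-\phi}{2(1+\phi)}.$$
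Hence $r^+=r$, and Theorem 2 completes the proof. $\square$
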